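\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Str}{\Omega^{\mathrm{String}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\midp}{mid}

\title{Montesinos twins, string bordism and the group $\Top(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

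\begin{document}

\begin{abstract}
Gay described a subgroup of the smooth mapping class group of $S^4$ generated by twists along Montesinos twins, and Gay and Hartman showed that it has at most two elements. We prove that it has exactly two and is a direct summand. The invariant we use is the string bordism class of a $9$--manifold built from unordered pairs of points. We then show that the generating twist is nontrivial even in $\pi_5(\Top(4)/O(4))$. It follows that $\pi_1(\Homeo(X),\Diff(X))$ is nontrivial for every closed orientable smooth $4$--manifold $X$, and that the twist is an exotic diffeomorphism of $X$ whenever $X$ is nonpositively curved, for example when $X$ is the $4$--torus or is hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

The smooth mapping class group $\pi_0(\Diff^+(S^4))$ is abelian, and we identify it in the usual way with the group $\pi_0(\Diff_c(\R^4))$ of isotopy classes of compactly supported diffeomorphisms of $\R^4$. Gay~\cite{Gay} showed that all of its elements come from loops of embedded $2$--spheres in $\#^n(S^2\times S^2)$. Let $\cM$ be the subgroup coming from loops which avoid a parallel copy of their basepoint. Gay proved that $\cM$ is also the subgroup obtained by surgery from loops of framed circles in $S^1\times S^3$, and his Theorem~4 generates $\cM$ by the twists along an explicit sequence of Montesinos twins $W(i)$. His Question~6 asks whether $\cM$ is trivial.

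Gay and Hartman~\cite{GH} proved that the single class $\theta=[\tau_{W(1)}]$ generates $\cM$ and that $\theta^2=1$. This class is also represented by Watanabe's theta graph diffeomorphism and by one of the barbell maps of Budney and Gabai; see~\cite{BG,GayTheta,Kos,Wat}.

Let $\nu$ generate the stable stem $\pi_3^s=\Z/24$. Its cube is nonzero in the string bordism group $\Str_9\cong(\Z/2)^2$. We begin by determining $\cM$.

\begin{theorem}\label{T:main}
There is a homomorphism $\Delta\colon\pi_0(\Diff^+(S^4))\to\Str_9$ with $\Delta(\theta)=\nu^3$. Hence $\cM\cong\Z/2$, and $\cM$ is a direct summand of $\pi_0(\Diff^+(S^4))$.
\end{theorem}

Gabai, Gay and Hartman~\cite{GGH} have announced that $\theta$ is detected by a $\Z/2$--valued invariant coming from pseudoisotopy theory, with the proof deferred to a sequel; see also~\cite{GabH}. Our argument is independent of theirs. Kang, Park and Taniguchi~\cite{KPT} recently proved that $\pi_0(\Diff^+(S^4))$ is nontrivial. They use a Seiberg--Witten homomorphism to $\Z/2$ which is nonzero on a certain involution and which vanishes on $\cM$. Pairing it with a functional of $\Delta$ that is nonzero on $\theta$ gives the following.

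\begin{corollary}
The class $\theta$ and the involution of~\cite{KPT} generate a direct summand $\Z/2\oplus\Z/2$ of $\pi_0(\Diff^+(S^4))$.
\end{corollary}

Our next result goes beyond both that announcement and~\cite{KPT}. Let $\Top(4)$ be the homeomorphism group of $\R^4$. Comparing the derivative of a diffeomorphism with its Alexander isotopy gives the smoothing theory homomorphism
\[ d\colon \pi_0(\Diff_c(\R^4))\to\pi_5(\Top(4)/O(4)), \]
whose definition we recall in Section~\ref{S:top}.

\begin{theorem}\label{T:top}
The homomorphism $\Delta$ vanishes on the kernel of $d$. Hence $d(\theta)$ has order two in $\pi_5(\Top(4)/O(4))$.
\end{theorem}

The stabilization map $\Top(4)/O(4)\to\Top/O$ is $5$--connected by~\cite[Theorem~8.7A]{FQ} (see also~\cite{GGHKP}). Since $\pi_5(\Top/O)=0$, Theorem~\ref{T:top} shows that this range is sharp.

Theorem~\ref{T:top} also lets us follow $\theta$ into other manifolds. Implanting $\theta$ in a ball of a $4$--manifold $X$ gives a diffeomorphism $\theta_X$, which the Alexander trick joins to the identity through homeomorphisms.

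\begin{theorem}\label{T:X}
Let $X$ be a closed connected oriented smooth $4$--manifold.
\begin{enumerate}
\item The diffeomorphism $\theta_X$, with its Alexander isotopy, is a nontrivial element of $\pi_1(\Homeo(X),\Diff(X))$.
\item If $X$ has a metric of nonpositive sectional curvature, then $\theta_X$ is exotic, i.e.\ topologically but not smoothly isotopic to the identity.
\end{enumerate}
\end{theorem}

Lin and Xie~\cite{LX} showed that $\Diff(X)\to\Homeo(X)$ is never rationally $2$--connected for such $X$; part~(1) says that it is never $1$--connected. The first exotic diffeomorphisms of closed aspherical $4$--manifolds were found by Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz~\cite{KLMM}, on manifolds built by the Davis reflection trick. Part~(2) gives them on $T^4$, on products of closed orientable surfaces of positive genus and on all closed orientable hyperbolic $4$--manifolds.

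We do not determine the whole mapping class group of $S^4$, and we do not settle Gay's Question~5, on twists along arbitrary twins. In particular we leave open:

\begin{question}
Is $\pi_0(\Diff^+(S^4))$ larger than $\Z/2\oplus\Z/2$?
\end{question}

The invariant $\Delta$ is a torsion relative of Kontsevich's configuration space integral for the theta graph~\cite{Kon}, with each of the three edges contributing a factor $\nu$. The cut and paste scheme by which we compute it, including the normalization of propagators, is modelled on work of Kuperberg and Thurston~\cite{KT}, Lescop~\cite{Les} and Watanabe~\cite{Wat}. Moriyama~\cite{Mor} earlier combined bordism with the involution on two-point configuration spaces to study the Rokhlin invariant. Theorem~\ref{T:top} is the analog of Lin and Xie's theorem~\cite{LX} that Kontsevich's rational classes depend only on a formal smooth structure.

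Section~\ref{S:def} defines $\Delta$. The proof of Theorem~\ref{T:main} occupies Sections~\ref{S:cut} and~\ref{S:value}, and the last two sections prove Theorems~\ref{T:top} and~\ref{T:X}.

\section{From diffeomorphisms to string manifolds}\label{S:def}

In this section we define $\Delta$ and show that it is a homomorphism. Manifolds are smooth unless called topological, corners are rounded without comment, and (co)homology is integral by default. A string structure on a manifold is one on its stable tangent bundle, and includes an orientation and a spin structure. We use the following standard facts.

\begin{enumerate}
\item[(S1)] The fiber of $B\mathrm{String}\to BO$ has homotopy groups $\Z/2,\Z/2,0,\Z$ in degrees $0,1,2,3$ and no others. So a string structure extends uniquely from $Z'$ to $Z$ if $H^k(Z,Z')=0$ for $k\le4$ and all coefficients. On a spin bundle the only obstruction is $p_1/2$, and a string structure can be \emph{twisted} by any class in $H^3$.
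\item[(S2)] We have $\Str_n=\pi_n^s$ for $n\le 6$, and $\pi_4^s=\pi_5^s=\Str_7=0$, and $\Str_9\cong(\Z/2)^2$; see~\cite{Gia,Toda}. The class $\nu^3$ is nonzero in $\Str_9$, since it is nonzero in $\pi_9\mathit{tmf}$~\cite{AHR,Bau}. Twisting a closed connected string $3$--manifold by a generator of $H^3$ changes its class by $\pm\nu$; here we take $\nu$ to be the image of a generator of $\pi_3(SO)$.
\item[(S3)] If $Z_1,Z_2,Z_3$ are compact string manifolds with the same boundary, then $[Z_1\cup-Z_2]+[Z_2\cup-Z_3]=[Z_1\cup-Z_3]$.
\end{enumerate}

Let $L$ be the tautological line bundle over $\RP^3$, so that $T\RP^3\oplus\R=4L$.

\begin{lemma}\label{L:s}
There is a string structure $s$ on $4L$ with $[\RP^3,s]=0$ whose pullback to $S^3$ is the trivial structure twisted by an odd class $m\in H^3(S^3)=\Z$.
\end{lemma}

\begin{proof}
Trivialize $4L=(S^3\times\mathbb H)/\pm1$ by $[v,w]\mapsto v^{-1}w$. Left multiplication generates $\pi_3(SO)$, so this structure has $m=\pm1$. Twisting by a generator of $H^3(\RP^3)$ changes $m$ by $\pm2$ and changes the bordism class by a generator of $\Str_3$. Some multiple of this twist makes the class zero.
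\end{proof}

We fix $s$ and $m$ from now on. The next lemma will make $\Delta$ independent of framings.

\begin{lemma}\label{L:proj}
Let $\xi$ be an oriented rank $4$ vector bundle over $S^6$. Its projectivization $\mathbb P(\xi)$ has a unique string structure extending $s$ on a fiber, and $[\mathbb P(\xi)]=0\in\Str_9$.
\end{lemma}

\begin{proof}
The first claim follows from (S1). Since $\mathrm{Spin}(4)=S^3\times S^3$ and $\pi_5(S^3)$ is generated by $\eta^2$, we have $\xi=f^*\xi'$ for a bundle $\xi'$ over $S^4$ and a map $f\colon S^6\to S^4$. The pair $(\mathbb P(\xi'),\RP^3)$ has no cohomology below degree $4$, and its $H^4$ is pulled back isomorphically from $H^4(S^4,\mathrm{pt})$. So there is a vector bundle $\zeta$ over $S^4$ such that $s$ extends to a string structure on $T\mathbb P(\xi')\oplus\zeta$.

Let $\Omega_7(\zeta)$ be the bordism group of maps $Z^7\to S^4$ with a string structure on $TZ\oplus\zeta$. The two cells of $S^4$ give an exact sequence
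\[ 0=\Str_7\to\Omega_7(\zeta)\to\Str_3, \]
whose last map takes the preimage of a point. As $[\RP^3,s]=0$, the manifold $\mathbb P(\xi')$ bounds some $Z^8\to S^4$ with such a structure. Make $f$ transverse to this map. The bundle $f^*\zeta$ is stably trivial, so the fiber product of $Z^8$ and $S^6$ is a string null-bordism of $\mathbb P(\xi)$.
\end{proof}

Let $J=[0,1]$ and $E_0=J\times\R^4$. A \emph{family} is a bundle $E\to J$ with fiber $\R^4$, identified with $E_0$ outside a compact subset of its interior. Families are classified by their monodromy in $\pi_0(\Diff_c(\R^4))$. A \emph{framing} of $E$ is a trivialization of its vertical tangent bundle which is standard outside such a compact set. We give the fibers the metric in which the framing is orthonormal.

\begin{lemma}\label{L:framing}
For $\phi\in\Diff_c(\R^4)$, the derivative $D\phi$ is zero in $\pi_4(SO(4))$. Thus every family has a framing.
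\end{lemma}

\begin{proof}
Let $G_4$ be the space of degree one self-maps of $S^3$. Sending $v$ to the direction of $\phi(x+rv)-\phi(x)$ defines an element of $G_4$ for $x\in\R^4$ and $0<r<\infty$. This extends continuously by $D\phi_x$ at $r=0$, and by the identity when $r=\infty$ or $x=\infty$. So $D\phi$ is zero in $\pi_4(G_4)$.

Now $SO(4)\to G_4$ is a map of split fibrations over $S^3$, which on the fibers induces the J--homomorphism $\pi_4(SO(3))\to\pi_7(S^3)$. This is an isomorphism of groups of order two, because $\pi_3(SO(3))\to\pi_6(S^3)$ is onto and both groups are generated by composites with $\eta$~\cite{Toda}. So $\pi_4(SO(4))\to\pi_4(G_4)$ is injective.
\end{proof}

Let $E$ be a framed family. Choose a large round ball $B\subset\R^4$, put $E_0^c=J\times B$, and let $E^c$ be the corresponding part of $E$, containing everything nonstandard in its interior. Choose a radial map $h\colon\R^4\to\R^4$ which is zero near $B$ and is the identity far away. It defines a map $h\colon E\to\R^4$ vanishing on $E^c$. For small $\epsilon$ and large $R$, let $N(E)$ be the space of unordered pairs $\{x,y\}$ in a common fiber of $E$ such that
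\[ \operatorname{dist}(x,y)\ge2\epsilon\qquad\text{and}\qquad |h(x)|^2+|h(y)|^2\le R^2. \]
This is a compact $9$--manifold homotopy equivalent to $\RP^3$.

Its boundary differs from that of $N(E_0)$ in two places. The pairs $\{\exp_z(\epsilon v),\exp_z(-\epsilon v)\}$ with $z\in E^c$ and $v\in S^3$ form a copy of $E^c\times\RP^3$. The pairs with $x\in E^c$ and $|y|=R$ form a copy of $E^c\times S^3$. So, writing $\Lambda=\RP^3\amalg S^3$, we obtain $\partial N(E)$ from $\partial N(E_0)$ by replacing $E_0^c\times\Lambda$ with $E^c\times\Lambda$.

A \emph{filling} of $E$ is a bordism $F$ rel boundary from $E_0^c$ to $E^c$. It gives a closed $9$--manifold
\[ \widehat N(E,F)=N(E)\cup-\bigl(N(E_0)\cup(F\times\Lambda)\bigr). \]
The manifold $E^c\cup-E_0^c$ is a homotopy $5$--sphere. There are no exotic spheres in dimensions $5$ and $6$~\cite{KM}, so there is a contractible filling $C$, unique up to diffeomorphism rel boundary. The space $N(E_0)\cup(C\times\Lambda)$ deformation retracts to a copy $\{z\}\times\RP^3$. Moreover
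\[ H^k(N(E),\partial N(E))\cong H_{9-k}(\RP^3)=0\qquad(k\le5) \]
with any coefficients. By (S1), $s$ extends uniquely to a string structure on $\widehat N(E,C)$.

\begin{definition}
If $E$ has monodromy $[\phi]$, set $\Delta([\phi])=\Delta(E)=[\widehat N(E,C)]\in\Str_9$.
\end{definition}

\begin{proposition}\label{P:hom}
The map $\Delta$ is a well-defined homomorphism.
\end{proposition}

\begin{proof}
Varying $B,h,\epsilon,R$, or changing the framing by a homotopy, does not change the string manifold. Up to homotopy, any other change of framing is by a map from a small ball $(D^5,\partial D^5)\subset E^c$ to $(SO(4),1)$. This cuts $\widehat N(E,C)$ along $D^5\times\RP^3$ and reglues it by that map. The result is the fiber sum of $\widehat N(E,C)$ with some $\mathbb P(\xi)\to S^6$ along $\RP^3$. By (S3) and Lemma~\ref{L:proj} the class is unchanged.

Suppose $E$ is standard over $[1/2,1]$ and $E'$ is standard over $[0,1/2]$, and let $E''$ combine their nonstandard parts. Choose the fillings to be products wherever the families are standard. The level $t=1/2$ cuts each closed manifold in two along the double of a fiber of $N(E_0)$, and by (S1) the string structures can be chosen one half at a time. Then (S3) gives $\Delta(E'')+\Delta(E_0)=\Delta(E)+\Delta(E')$. Finally $\Delta(E_0)=0$, since it is represented by a double.
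\end{proof}

We may replace the standard framing of the model fiber $\R^4$ throughout by any framing joined to it by a compactly supported homotopy. The homotopy extends to the framing of $E$, so the class is the same.

\section{Turning a pair of barbells into a product manifold}\label{S:cut}

Our goal in this section is to exhibit an element of $\cM$ whose invariant is the class of a product $A^5\times Y^4$. To cut and paste, we first need a local description of the string structure on $\widehat N$.

Attach cells of dimension at least $5$ to $\RP^3$ to kill its homotopy groups above degree $3$, and call the result $K$. Its double cover $\widetilde K\supset S^3$ is a $K(\Z,3)$, and the deck transformation acts trivially on $\pi_3$. By (S1), $s$ extends to $4L$ over $K$. Over $\widetilde K$ it becomes the trivial structure twisted by $m$ times the fundamental class.

Write $Q(Z)$ for the space of unordered pairs of distinct points of $Z$. For a family $E$, we let $Q(E)$ contain only the pairs lying in a common fiber over $\inte J$. Let $L$ also denote the line bundle of the double cover by ordered pairs. Taking the sum and difference of two tangent vectors, a framing gives an isomorphism $TQ(E)\cong\R^5\oplus4L$.

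\begin{definition}
A \emph{propagator} for a framed $\R^4$ is an equivariant map from ordered pairs $(x,y)$ to $\widetilde K$ with the following values outside a compact set. If $x$ or $y$ is far away, it is the direction of $h(x)-h(y)$. If $x$ and $y$ are close, it is the direction of the short geodesic from $y$ to $x$ at its midpoint, read in the framing. A propagator for a framed family satisfies the same conditions, and equals a fixed propagator of the model fiber near $\partial J$.
\end{definition}

Propagators exist and are unique up to compactly supported homotopy, since $H_c^3$ and $H_c^4$ of both $Q(\R^4)$ and $Q(E)$ vanish by duality. Two equivariant maps given over a closed subspace $Q'$ and agreeing outside a compact set have a difference class in $H^3_c(Q')$. When it vanishes, homotopy extension lets us make them equal over $Q'$.

A propagator pulls $s$ back to a string structure on $Q(E)$. For small $\epsilon$ and large $R$, its restriction to $E^c\times\Lambda$ is the product of the structure on $E^c$ given by the framing with a fixed structure on $\Lambda$. So if $F$ is a string bordism between the framed manifolds $E_0^c$ and $E^c$, then $\widehat N(E,F)$ is a string manifold. For $F=C$ this is our earlier structure, by uniqueness. By (S3),
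\begin{equation}\label{E:fill}
[\widehat N(E,F)]=\Delta(E)\pm[F\cup-C]\cdot[\Lambda].
\end{equation}
We call $F$ \emph{good} if $[F\cup-C]=0\in\Str_6$. This depends only on the string manifold $F$.

Next we recall the barbell map of~\cite{BG}, in a form suited to $\cM$. Let $U=(S^2\times D^2)\natural(S^2\times D^2)$, a neighborhood of two spheres (the cuffs) joined by an arc (the bar). Surger the first cuff. Push an arc of the resulting framed circle along the bar, sweep it once over the second cuff, and bring it back. The framing comes back too, since isotopies preserve spin structures. Extend to an ambient isotopy rel boundary whose last map is the identity near the circle, and undo the surgery. This gives a diffeomorphism $\beta$ of $U$ rel boundary with two properties.
\begin{enumerate}
\item[(B1)] If $D$ is a normal disk of the first cuff, then $\beta(D)-D$ is homologous to plus or minus the second cuff, modulo the first. Indeed, this is the class swept out by the circle.
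\item[(B2)] If $U\subset S^4$ has unknotted first cuff, then $[\beta]\in\cM$. Indeed, $\beta$ then comes from a loop of framed circles in $S^1\times S^3$; see~\cite[Section~6]{Gay}.
\end{enumerate}

Let $S_1\cup S_2\subset\R^4$ be an unlink of $2$--spheres, joined by an arc $\alpha_0$. Take a small $2$--disk missing the spheres and meeting $\alpha_0$ in an arc of its boundary $\gamma$. Let $\alpha_1$ be $\alpha_0$ pushed across this disk. Let
\[ V\simeq S^2\vee S^2\vee S^1 \]
be a regular neighborhood of $S_1\cup S_2\cup\alpha_0\cup\gamma$, and let $U'$ be a regular neighborhood of the union of $V$ and the disk. Sliding the bar across the disk gives a path of barbell maps $\beta_\sigma$, $\sigma\in[0,1]$, supported in copies $U_\sigma\subset U'$ of $U$, with $U_0,U_1\subset V$. Put $\psi=\beta_1\beta_0^{-1}$.

The manifold $U$ is built from its boundary with $2$--handles and one $4$--handle, and $\pi_2(SO(4))=0$. So Lemma~\ref{L:framing} shows that $D\beta_0$ is null-homotopic on $U_0$ rel boundary. Carry a null-homotopy along the path $\beta_\sigma$, keeping it supported in $U_\sigma$. This frames the bundle $V_1\to J$ with fiber $V$ and monodromy $\psi$. It has the same framed boundary as $V_0=J\times V$, and by construction:
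\begin{enumerate}
\item[(B3)] After extension by a product to the fiber $U'$, the framed bundle $V_1$ is trivial rel boundary, up to homotopy of the framing.
\end{enumerate}

We now embed $V$ in a second way. Take a ball $B'$ with $U'\subset\inte B'$ and $B'\subset\inte B$. Let $O$ be the union of $\R^4\setminus\inte B'$, a slightly thickened copy of $V$, and a tube joining the two. Write $O=O'\cup H$, where $H$ is a $1$--handle around a subarc of $\alpha_1\setminus\alpha_0$. Let $e_0\colon O\to\R^4$ be the inclusion. Define an embedding $e_1$, equal to $e_0$ near $O'$, by rerouting $H$ so that $e_1(\gamma)$ is the commutator of meridians in $\pi_1(\R^4\setminus(S_1\cup S_2))$. Of the two framings of the new handle, choose the one for which $De_1$ is null-homotopic rel $O'$.

For $j=0,1$, let $Y_j$ be the closure of $\R^4\setminus e_j(O)$, and let $M_j=O\cup Y_j=\R^4$. Give $M_0$ the standard framing. Its restriction to a neighborhood of $O$ extends to a framing of $M_1$, which is homotopic to the standard one with compact support and rel a neighborhood of $O'$.

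For $i,j\in\{0,1\}$, let $E_{ij}$ be the framed family obtained from $J\times M_j$ by replacing $J\times V$ with $V_i$. The monodromies of $E_{00}$, $E_{01}$ and $E_{10}$ are trivial. By (B2), the monodromy of $E_{11}$ lies in $\cM$.

\begin{lemma}\label{L:prop}
There are propagators $g_{ij}$ for the $E_{ij}$, with $g_{0j}$ independent of $t\in J$, such that $g_{0j}=g_{1j}$ on pairs with no point in $\inte V_i$, and $g_{i0}=g_{i1}$ on pairs with no point in $\inte Y_j$.
\end{lemma}

\begin{proof}
For a pointed finite complex $T$, let $\mathsf S(T)$ be the quotient of $T\wedge T$ by the swap, with the diagonal collapsed to the basepoint. This is a homotopy functor. On one-point compactifications we have $Q(Z)^+=\mathsf S(Z^+)$, and
\[ \mathsf S(T\vee T')=\mathsf S(T)\vee\mathsf S(T')\vee(T\wedge T'),\qquad \mathsf S(S^n)=\Sigma^{n+1}\RP^{n-1}_+. \]

Choose a propagator $g_0$ for $M_0$. Following the homotopy of framings, deform it rel $Q(O')$ to a propagator $g_1$ for $M_1$. We have $O^+\simeq(O')^+\vee S^1$, $(O')^+\simeq S^2\vee S^2$ and $\mathsf S(S^1)=S^2$. So a class in $H^3_c(Q(O))$ is determined by its restriction to $Q(O')$ and its values on $S_1\times\gamma$ and $S_2\times\gamma$. The degree of $g_j$ on $S_k\times\gamma$ is the linking number of $S_k$ and $e_j(\gamma)$, which is zero. We may therefore arrange that $g_0=g_1$ over $Q(O)$. Let $g_{0j}$ be $g_j$ on every fiber.

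Next let $Z=M_0\setminus\inte V$ and $Z'=M_0\setminus\inte U'$. Over $J\times Q(Z)$, a propagator for $E_{10}$ differs from $g_{00}$ by a class in
\[ H_c^3(\inte J\times Q(Z))=H^2(\mathsf S(Z^+)). \]
By (B3) and uniqueness of propagators, this class restricts to zero over $Z'$. Now $Z$ is obtained from $Z'$ by attaching one $2$--handle, and this does not change $\pi_1$, which in both cases is the group of the unlink. So $Z^+\simeq(Z')^+\vee S^2$. The summands $\mathsf S(S^2)$ and $(Z')^+\wedge S^2$ have no $H^2$, so the class is zero. This gives $g_{10}$.

The conditions of the lemma now prescribe $g_{11}$, consistently, everywhere except on the interior of $V_1\times Y_1$. This $9$--manifold has no homology above degree $4$, since $V$ and $Y_1$ have none above degree $2$ (for $Y_1$, use Alexander duality). So $H^4(V_1\times Y_1,\partial)=0$ and the prescription extends.
\end{proof}

From here on we extend the four families as products over a slightly longer interval, so that $V_i$ lies in the interior of $E_{ij}^c$. Define closed stably framed manifolds
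\[ A=V_1\cup-V_0,\qquad Y=Y_1\cup-Y_0. \]
Since $\Str_5=0$, there is a string bordism $F_V$ rel boundary from $V_0$ to $V_1$. Let $F_{0j}$ be the product filling of $E_{0j}$, and let $F_{1j}$ be the filling of $E_{1j}$ obtained by attaching $F_V$ to the top of $F_{0j}$.

\begin{lemma}\label{L:good}
We can choose $F_V$ so that all four fillings are good.
\end{lemma}

\begin{proof}
The $F_{0j}$ are balls, so they are good. By a connected sum of $F_V$ with a closed string manifold we can make $F_{10}$ good. So it suffices to show that $F_{10}$ and $F_{11}$ are isomorphic string manifolds.

The manifold $F_{1j}$ is a $6$--ball with $F_V$ attached along the embedding $\mathrm{id}\times e_j$ of $J\times V$ into its boundary $S^5$. These embeddings agree on $J\times V'$, where $V'=V\cap O'$, and what remains is one $5$--dimensional $1$--handle. The complement of $J\times V'$ in $S^5$ is simply connected, since $V'$ has a $2$--dimensional spine. So the two core arcs are isotopic in this complement. Their framings correspond because $De_1$ is null-homotopic rel $O'$. Hence the attaching maps are ambiently isotopic rel $J\times V'$.

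The resulting diffeomorphism preserves the string structures on the ball and on $F_V$, and preserves their identification over $J\times V'$. By (S1) such an identification extends over a $1$--handle in at most one way up to homotopy.
\end{proof}

The propagators $g_{ij}$ on the four pieces $V_i\times Y_j$ fit together to give a map $A\times Y\to\widetilde K$, and hence a class $\omega\in H^3(A\times Y)$.

\begin{proposition}\label{P:product}
The invariant $\Delta(E_{11})$ is represented by $A\times Y$, with the string structure of its product framing twisted by $m\omega$.
\end{proposition}

\begin{proof}
Let $X_{ij}=\widehat N(E_{ij},F_{ij})$, with the string structures given by Lemmas~\ref{L:prop} and~\ref{L:good}. By~\eqref{E:fill}, $[X_{11}]=\Delta(E_{11})$ and the other three classes vanish.

Let $\rho$ be a bump function on $E_{ij}$, equal to $1$ near $V_i$ and decreasing to $0$ across a thin outer collar of $V_i$ which misses $Y_j$. Use the same function on the collar for all $i,j$. Extend $\rho(x)+\rho(y)$ from $N(E_{ij})$ to $X_{ij}$, making it at least $1$ on $F_V\times\Lambda$ and damping it to $0$ across $F_{0j}\times\Lambda$, again in the same way for all $i,j$. Let $R_{ij}$ be the set where this function is at least some common regular value in $(0,1)$.

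The complement of $R_{ij}$ is independent of $i$ as a string manifold. So by (S3),
\[ [X_{1j}]-[X_{0j}]=[D_j],\qquad\text{where } D_j=R_{1j}\cup-R_{0j}. \]
In $D_j$, the pairs having a point in $Y_j$ form a copy of $A\times Y_j$, and the rest of $D_j$ is independent of $j$. So $[D_1]-[D_0]=[A\times Y]$, signs being irrelevant in $\Str_9$. On $A\times Y$ the pairs are ordered, so $L$ is trivialized. The string structure is therefore that of the framing, twisted by $m\omega$.
\end{proof}

\section{Nontriviality of $\theta$}\label{S:value}

To finish the proof of Theorem~\ref{T:main}, we identify $\omega$ and then evaluate the twisted product.

\begin{lemma}\label{L:omega}
We have $\omega=a_1b_1+a_2b_2+a_3b_3$, where
\[ a_1,a_2\in H^2(A),\quad a_3\in H^1(A),\quad b_1,b_2\in H^1(Y),\quad b_3\in H^2(Y), \]
and these classes have the following properties.
\begin{enumerate}
\item The number $\langle a_1a_2a_3,[A]\rangle$ is odd.
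\item The number $\langle b_1b_2b_3,[Y]\rangle$ is odd.
\item The framed hypersurfaces in $Y$ dual to $b_1$ and $b_2$ are zero in $\pi_3^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H^k(A,V_0)\cong H_{5-k}(V)$. The only connecting map of this pair which could be nonzero is $H^2(V)\cong H_2(V,\partial V)\to H_2(V)$, given up to sign by $D\mapsto\psi(D)-D$. It vanishes, because $\psi$ is isotopic to the identity in $U'$ and $H_2(V)\cong H_2(U')$. Thus $H^*(A)$ is free, and restricts isomorphically to $H^*(V)$ in degrees at most $2$. Let $a_1,a_2,a_3$ be the classes dual to $S_1,S_2,\gamma$. By the K\"unneth theorem,
\[ \omega=a_0+a_1b_1+a_2b_2+a_3b_3+b_0 \]
with $a_0\in H^3(A)$ and $b_0\in H^3(Y)$. Up to sign, the restrictions of $b_1,b_2,b_3$ to $Y_j$ are the linking numbers with $S_1,S_2,e_j(\gamma)$.

The class $a_0$ is given by the propagators on $A\times\{y\}$ for $y\in Y_0$. Moving $y$ far away within $M_0\setminus V$ deforms this map to a constant, so $a_0=0$. Likewise $b_0=0$, by moving a point of $V$ far away within $O$.

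(1) Let $\widetilde A\supset\widetilde V$ be the infinite cyclic covers defined by $a_3$, and lift a normal disk of $S_1$ to a disk $D\subset\widetilde V$. The bars $\alpha_0$ and $\alpha_1$ lead from $D$ to lifts $\widetilde S_2$ and $z\widetilde S_2$ of $S_2$, where $z$ generates the deck group. By (B1), the lift of $\psi$ satisfies
\[ [\psi(D)-D]=\pm(z-1)[\widetilde S_2]. \]
In $\widetilde A$ the left side bounds the union of the two copies of $J\times D$. In the exact sequence
\[ H_3(A)\xrightarrow{\partial}H_2(\widetilde A)\xrightarrow{z-1}H_2(\widetilde A) \]
we therefore have $[\widetilde S_2]=\partial c$ for some $c$. The projection of $\partial c$ to $A$ is $\pm a_3\cap c$, so $\langle a_2a_3,c\rangle=\pm1$. The Poincar\'e dual of $c$ is a combination of $a_1$ and $a_2$. Since $A$ is spin, $a_2^2a_3\equiv\mathrm{Sq}^2(a_2a_3)=0$ modulo $2$. This proves (1).

(2) Push $\gamma$ into $\partial Y_0=\partial Y_1$. Both $\pi_1(Y_j)$ are the group of the unlink, so this curve bounds a singular disk in $Y_0$, and in $Y_1$ it bounds a singular punctured torus whose generators are the two meridians. Their union is a singular torus $T$ with $\langle b_1b_2,T\rangle=\pm1$. On $Y_0$, the Poincar\'e dual of $T$ is the linking number with $\gamma$. So the Poincar\'e dual of $b_3$ differs from $\pm T$ by a class from $H_2(Y_1)$. That group is generated by a linking sphere of $e_1(\gamma)$, on which $b_1b_2$ vanishes. This proves (2).

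(3) Fix $k\in\{1,2\}$. Represent the linking number with $S_k$ by maps $M_j\setminus S_k\to S^1$ which are constant near infinity and are the angular coordinate near $S_k$. They may be chosen equal on $O\setminus S_k$, where they represent the same class. A common regular value gives Seifert hypersurfaces $\Sigma_0,\Sigma_1$ for $S_k$ which agree in $O$. The hypersurface dual to $b_k$ is, up to sign, framed bordant to $\Sigma_1\cup-\Sigma_0$. Now regard both $\Sigma_j$ as lying in $\R^4$. The two framings of $\R^4$ are homotopic rel a neighborhood of $S_k$, and so are the two maps to $S^1$; the homotopies may be taken constant near infinity, since $O'$ joins $S_k$ to infinity. A regular preimage under the homotopy is a framed bordism rel boundary from $\Sigma_0$ to $\Sigma_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The classes $a_k$ and $b_k$ make $A$ and $Y$ into framed bordism classes
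\[ \mathsf a\in\Omega_5^{\mathrm{fr}}(\CP^\infty\times\CP^\infty\times S^1),\qquad \mathsf b\in\Omega_4^{\mathrm{fr}}(S^1\times S^1\times\CP^\infty). \]
Forming a product and twisting by $m\sum a_kb_k$ defines a $\pi_*^s$--bilinear pairing $\langle\, ,\rangle$ from the framed bordism groups of these two spaces to $\Str_*$. By Proposition~\ref{P:product} and Lemma~\ref{L:omega}, $\Delta(E_{11})=\langle\mathsf a,\mathsf b\rangle$.

On either side, let $p_k$ replace the $k$th coordinate by the basepoint. These commuting idempotents are self-adjoint, since applying $p_k$ on either side just deletes the term $a_kb_k$. For $I\subset\{1,2,3\}$, let $\mathsf a_I,\mathsf b_I$ be the images of $\mathsf a,\mathsf b$ under $\prod_{k\in I}(1-p_k)\prod_{k\notin I}p_k$. Then
\[ \langle\mathsf a,\mathsf b\rangle=\sum_I\langle\mathsf a_I,\mathsf b_I\rangle, \]
and $\mathsf a_I,\mathsf b_I$ lie in the reduced stable homotopy groups of the smash products of the factors indexed by $I$. We take the terms in turn.
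\begin{itemize}
\item For $I=\emptyset$, we have $\mathsf b_I\in\pi_4^s=0$.
\item For $I=\{1\}$ or $\{2\}$, the class $\mathsf b_I\in\pi_3^s$ is zero by Lemma~\ref{L:omega}(3).
\item For $I=\{3\}$, we have $\mathsf a_I\in\pi_4^s=0$.
\item For $I=\{1,3\}$ or $\{2,3\}$, we have $\mathsf b_I\in\widetilde\pi_3^s(\CP^\infty)$. This group is zero, as the $4$--cell is attached by $\eta$.
\item For $I=\{1,2\}$, the class $\mathsf b_I\in\widetilde\pi_4^s(S^2)$ is a multiple of $\eta^2$. So the term lies in $\eta^2\cdot\Str_7=0$.
\item For $I=\{1,2,3\}$, the Hurewicz theorem shows that both groups are infinite cyclic, generated by $S^2\times S^2\times S^1$ and $S^1\times S^1\times S^2$ with bounding framings. By Lemma~\ref{L:omega}(1) and~(2), $\mathsf a_I$ and $\mathsf b_I$ are odd multiples of these generators. The generators pair to a product of three copies of $S^2\times S^1$, each twisted by $m$, which is $\pm(m\nu)^3$.
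\end{itemize}
Since $m$ is odd and $2\nu^3=0$, we get $\Delta(E_{11})=\nu^3\ne0$.

The monodromy of $E_{11}$ lies in $\cM$, and $\cM=\{1,\theta\}$ by~\cite{GH}. So this monodromy is $\theta$, and $\theta\ne1$. Composing $\Delta$ with a homomorphism $\Str_9\to\Z/2$ which is nonzero on $\nu^3$ splits the inclusion of $\cM$.
\end{proof}

\section{From smooth framings to topological framings}\label{S:top}

We now prove Theorem~\ref{T:top}, beginning with the definition of $d$. Let $X$ be a closed smooth $4$--manifold, or let $X=\R^4$ with everything compactly supported. Let $\Gamma(X)$ be the space of vector bundle structures on the tangent microbundle of $X$, based at $TX$. It is the space of sections of the bundle with fiber $\Top(4)/O(4)$ associated to the frame bundle.

An element of $\pi_1(\Homeo(X),\Diff(X))$ gives a topological $X$--bundle over the square $J^2$ which is trivialized over three sides and smooth over the fourth. Its vertical tangent microbundle has a vector bundle structure over $\partial J^2$. This defines a homomorphism
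\[ d_X\colon\pi_1(\Homeo(X),\Diff(X))\to\pi_1(\Gamma(X)), \]
which vanishes on an element exactly when that structure extends over the square. For $X=\R^4$, the Alexander trick identifies the source with $\pi_0(\Diff_c(\R^4))$, the target is $\pi_5(\Top(4)/O(4))$, and $d_X$ is $d$.

A \emph{topological string manifold} is a topological manifold with a lift of its stable tangent microbundle to $B\mathrm{String}$. The Pontryagin--Thom construction gives a closed one a class in $\pi_*(M\mathrm{String})=\Str_*$. This class is the usual one for smooth manifolds, is multiplicative, and vanishes on boundaries, so (S3) still holds.

We use two further tools. The tangent microbundle of a topological fiber bundle splits into base and vertical parts, and the splitting is a contractible choice; we take it to be smooth where the bundle is smooth. Also, a map from a topological $n$--manifold to $\R^4$ can be made transverse to $0$ by a small perturbation, rel a closed set near which it is already transverse, provided $n\ne4,8$~\cite[Essay~III]{KS}. The zero set then has a product neighborhood on which the map is the projection. We need $n=10$ and $n=14$.

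\begin{proof}[Proof of Theorem~\ref{T:top}]
Suppose $d([\phi])=0$. The Alexander isotopy gives a topological bundle $\cE\to J^2$ which restricts to $E_0$ over one side and to a family $E$ with monodromy $\phi$ over the opposite side. It is standard outside a topological $6$--ball $F$, which is a topological filling of $E$. By the \emph{smooth part} we mean a small neighborhood of $\cE\setminus\inte F$.

By hypothesis the vertical tangent bundle of the smooth part extends to a vector bundle structure over $F$. Since $F$ is a ball, the standard framing extends to a trivialization of this bundle. We get a framing of $E$, and a trivialization of the vertical microbundle of $\cE$. Represent the latter by a continuous family of fiberwise charts $\exp_z$, for $z\in\cE$, defined on a small ball in $\R^4$ and with $\exp_z(0)=z$. On the smooth part take them to be the Riemannian exponential maps.

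Let $\cQ$ be the space of unordered pairs of distinct points in a common fiber of $\cE$ with $|h(x)|^2+|h(y)|^2\le R^2$. It is a topological $10$--manifold homotopy equivalent to $\RP^3$, with one end, along the diagonal. The charts at $x$ and $y$ identify its tangent microbundle with $\R^6\oplus4L$, so $s$ makes it a topological string manifold. If its end were a product with $\RP^3$ over $\cE$, cutting the end off would leave a null-bordism of $\widehat N(E,F)$. However, the pairs $\{\exp_z(u),\exp_z(-u)\}$ need not parametrize the end when the charts are merely topological. We will replace the end by one which is a product.

For small $\delta$ and much smaller $\epsilon$, put
\[ \mathcal U=\cE\times\{c\in\R^4:|c|<\delta\}\times(0,4\epsilon)\times\RP^3. \]
Send $(z,c,r,\pm v)$ to the point $z$ together with the pair $q=\{\exp_z(c+rv),\exp_z(c-rv)\}$, and keep only the points for which $q\in\cQ$. This identifies $\mathcal U$ with an open subset of the $14$--manifold $\cE\times_{J^2}\cQ$. Thus $\mathcal U$ has two topological string structures. One is the product structure, in which the tangent directions at the two points of $q$ are framed by the chart at $z$. The other is restricted from $\cE\times_{J^2}\cQ$, and frames them by their own charts. Shrinking $c+rv$ and $c-rv$ to $0$ gives a homotopy between these structures, which is linear on the smooth part. We use it to identify them.

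By the Tietze theorem, choose a continuous symmetric fiberwise function $\midp(x,y)$ with $\midp(x,x)=x$, equal to the geodesic midpoint for close pairs in the smooth part. Define
\[ \mu=\exp_z^{-1}(\midp(q))\ \text{ on }\mathcal U,\qquad G(z,u)=\exp_{\exp_z(u)}^{-1}(z). \]
Then $G(z,u)=0$ exactly when $u=0$. Also $\mu\to c$ uniformly as $r\to0$, so we may assume $|\mu-c|<\delta/2$ on $\mathcal U$. The map $G(z,\mu)=\exp_{\midp(q)}^{-1}(z)$ is a fiber coordinate for the projection to $\cQ$, centered on the graph of $\midp$. It is therefore transverse to $0$, and its zero set is a neighborhood of the end of $\cQ$, with the string structure of $\cQ$.

Let $\lambda(r)$ be a cutoff equal to $1$ for $r\le2\epsilon$ and to $0$ for $r\ge3\epsilon$. Replace $G(z,\mu)$ by
\[ \Phi=G\bigl(z,(1-\lambda)\mu+\lambda c\bigr). \]
The zeros of $\Phi$ have $|c|<\delta/2$. On the smooth part, $\mu$ vanishes at $c=0$ and is $C^1$--close to the identity as a function of $c$. So there the zero set is still $\{c=0\}$, cut out smoothly and transversely.

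For $r\le2\epsilon$ we have $\Phi=G(z,c)$, which is independent of $r$ and $v$. Perturb $G$ to be transverse to $0$, rel the smooth part. Its zero set is then a framed topological $6$--manifold, obtained from $\cE$ by replacing $F$ with some compact $F'$ having the same boundary. Use this perturbation of $\Phi$ for $r\le3\epsilon/2$. Then make $\Phi$ transverse everywhere, rel the smooth part and the regions $r\le\epsilon$ and $r\ge7\epsilon/2$.

Replace the neighborhood of the end of $\cQ$ by the new zero set, and discard the part with $r<\epsilon$. This gives a compact topological string $10$--manifold. Its boundary is obtained from $\widehat N(E,C)$ by replacing $C\times\RP^3$ with $F'\times\RP^3$ and $C\times S^3$ with $F\times S^3$. The structures on these two pieces are products. On the rest of the boundary the vector bundle structure is the smooth one, and the string structure restricts to $s$ on $\RP^3$. So putting $C\times\Lambda$ back gives the string manifold defining $\Delta([\phi])$, and (S3) gives
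\[ 0=\Delta([\phi])\pm[F'\cup-C]\cdot[\RP^3,s]\pm[F\cup-C]\cdot[S^3]. \]
The middle term vanishes by Lemma~\ref{L:s}. In the last term, $F\cup-C$ is a topological $6$--sphere. Since $\pi_6(\Top/O)=0$, it has only one topological string structure for each orientation, and that structure bounds. Hence $\Delta([\phi])=0$.

Theorem~\ref{T:main} now gives $d(\theta)\neq0$, and $\theta^2=1$.
\end{proof}

\section{Twin twists in other $4$--manifolds}

Let $X$ be a closed connected oriented smooth $4$--manifold and let $B\subset X$ be a ball. Extending sections from $B$ by the basepoint gives a homomorphism
\[ \imath_*\colon\pi_5(\Top(4)/O(4))\to\pi_1(\Gamma(X)). \]
By construction, $d_X$ takes $\theta_X$ with its Alexander isotopy to $\imath_*d(\theta)$. Theorem~\ref{T:X} will follow from two lemmas.

\begin{lemma}\label{L:inj}
The homomorphism $\imath_*$ is injective.
\end{lemma}

\begin{proof}
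Let $T=\Omega^2(\Top(4)/O(4))$ and $\Pi=\pi_3(T)$. By the stability theorem of~\cite{FQ} quoted in the introduction, $T$ is connected with $\pi_1(T)=\Z/2$ and $\pi_2(T)=0$. Consider the fibration given by restricting sections to $X\setminus\inte B$. Its exact sequence shows that an element of $\ker\imath_*$ is the obstruction in $H^4(X;\Pi)=\Pi$ to extending some section of the associated $T$--bundle from $X\setminus\inte B$ to $X$.

The universal such bundle over $BSO(4)$ has a section, so its first fiberwise Postnikov stage is $BSO(4)\times\RP^\infty$. The next $k$--invariant is a class $k\in H^4(BSO(4)\times\RP^\infty;\Pi)$ which vanishes on $BSO(4)$. The coefficients are untwisted because $T$ is a loop space. Our section determines a class $x\in H^1(X;\Z/2)$, and its obstruction is $\langle k,(TX,x)_*[X]\rangle$. This depends only on the image of $[X]$ in
\[ H_4(BSO(4)\times\RP^\infty,BSO(4))\cong H_4(BSO\times\RP^\infty,BSO). \]
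That image is an oriented bordism invariant of $(X,x)$, and it is zero when $x=0$. But $\Omega_4^{SO}(\RP^\infty)=\Omega_4^{SO}$, so it is always zero.
\end{proof}

The use of the sphere at infinity in the next proof follows Farrell and Hsiang~\cite{FH}.

\begin{lemma}\label{L:npc}
If $X$ is nonpositively curved, then $d_X$ vanishes on the image of $\pi_1(\Homeo(X))$.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1(X)$. A loop of homeomorphisms lifts to a path of $\pi$--equivariant homeomorphisms of the universal cover $\widetilde X$, from the identity to a central deck transformation $g$. The displacement function of $g$ is convex and bounded, hence constant, so every point lies on an axis of $g$. The $\pi$--invariant vector field $x\mapsto\exp_x^{-1}(gx)$ therefore has time one flow $g$, and it generates a loop of diffeomorphisms of $X$. Composing with the inverse of this loop does not change the class in $\pi_1(\Homeo(X),\Diff(X))$. So we may assume $g=1$.

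Let $\cX\to S^2$ be the $X$--bundle defined by our loop, and $\widetilde\cX\to S^2$ the $\widetilde X$--bundle defined by its lift. We must extend the vector bundle structure on the vertical microbundle of $\cX$ from one fiber to all of $\cX$. This microbundle is represented by the $\R^4$--bundle
\[ (\widetilde\cX\times_{S^2}\widetilde\cX)/\pi\to\cX. \]
The visual sphere $S_\infty$ compactifies $\widetilde X$ to a closed $4$--ball on which $\pi$ acts. Our lifted homeomorphisms move points a uniformly bounded distance, so they extend continuously by the identity on $S_\infty$. Hence the displayed bundle is the interior of a closed ball bundle with boundary $\widetilde\cX\times_\pi S_\infty$.

This boundary is the pullback of $\widetilde X\times_\pi S_\infty$ under a classifying map $f\colon\cX\to B\pi=X$, which we can take to be the identity on the given fiber. By the Alexander trick, $\Homeo(D^4)\to\Homeo(S^3)$ is a homotopy equivalence. So the vertical microbundle is isomorphic to $f^*TX$ rel that fiber, and this gives the required extension.
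\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:X}]
By Theorem~\ref{T:top} and Lemma~\ref{L:inj}, $\imath_*d(\theta)\ne0$, which proves (1). If $\theta_X$ were smoothly isotopic to the identity, its class in $\pi_1(\Homeo(X),\Diff(X))$ would come from $\pi_1(\Homeo(X))$. For nonpositively curved $X$, Lemma~\ref{L:npc} would then give $\imath_*d(\theta)=0$. This contradiction proves (2).
\end{proof}

\end{document}
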